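\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sV}{\mathsf V}
\newcommand{\Mloc}{{\rm M}^{\rm loc}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\val}{\operatorname{val}}

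\begin{document}

\title[Mod $p$ cohomology over ramified primes]{Semi-stable models and the mod $p$ cohomology of Shimura varieties over ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mod $p$ cohomology of a Shimura variety with coefficients in a generic Serre weight vanishes below the middle degree. The group may be ramified or non-quasi-split at $p$, the level at $p$ is any parahoric subgroup, and we do not localize at a Hecke ideal. The result holds for all data of abelian type without factors of type $D^{\mathbb H}$, in particular for unitary groups of every signature over ramified primes. The proof combines a semi-stable resolution of the Iwahori local model with the Hodge--Tate period map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
One reason to construct semi-stable models of Shimura varieties is that they give access to cohomology with $p$-adic and $p$-torsion coefficients at a prime $p$ of bad reduction. For unitary groups over a ramified prime, such models were found by Kr\"amer \cite{Kr} in signature $(n-1,1)$ and by Zachos \cite{Z} in signature $(n-2,2)$; see \cite{Ge}, \cite{YZZ} for other groups. In this paper we use a resolution of this kind to prove a vanishing theorem.

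In characteristic zero, cohomology with regular coefficients vanishes below the middle degree \cite{LiS}. Lan and Suh \cite{LS1}, \cite{LS2} proved a version with $p$-torsion coefficients for PEL varieties. They need good reduction at $p$ and a weight which is small compared with $p$. Emerton and Gee \cite{EG} used semi-stable models of level $\Gamma_1(p)$ in signature $(n-1,1)$ to obtain vanishing after localization at suitable maximal ideals of the Hecke algebra. Very general results are now known for Hecke ideals which are generic at an auxiliary prime \cite{CS}, \cite{HL}, \cite{YZ}; see also \cite{Or} for de Rham cohomology at good primes. Here we put a condition on the weight only, and we allow bad reduction.

\subsection{}
Let $(\mathbf G,X)$ be a Shimura datum, $d=\dim X$, $G=\mathbf G_{\Q_p}$ and $k=\overline{\mathbb F}_p$. Let $K_p\subset G(\Q_p)$ be a parahoric subgroup and $I=\cG(\Z_p)\subset K_p$ an Iwahori subgroup. The maximal reductive quotient of $\cG_{\mathbb F_p}$ is a torus $S$. Let $S^{\rm sc}$ be the corresponding torus for the simply connected cover of $G^{\rm der}$. An element $\beta\in X_*(S^{\rm sc})$ lifts to a cocharacter of $G$ over $\breve\Q_p$. We write $\|\beta\|$ for its largest weight on ${\rm Lie}\,G$.

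Let $\Phi$ be the Frobenius endomorphism of $S$. It acts on $X^*(S)$ as $p$ times an automorphism of finite order. A smooth character $\chi:I\to k^\times$ factors through $S(\mathbb F_p)$, where it is the restriction of some $\kappa\in X^*(S)$. The element
\[
\theta_\chi=(\Phi-1)^{-1}\kappa\in X^*(S)\otimes\Q/\Z
\]
depends only on $\chi$. If $S$ is split, it is $\kappa/(p-1)$.

A \emph{Serre weight} is an irreducible smooth $k$-representation $\sigma$ of $K_p$. Its invariants under the pro-$p$ radical of $I$ form a line, on which $I$ acts by a character $\chi_\sigma$.

\begin{Definition}
Let $\delta\geq1$ be an integer. The character $\chi$ is \emph{$\delta$-generic} if $p>\delta$ and, for all nonzero $\beta\in X_*(S^{\rm sc})$ with $\|\beta\|\leq\delta$, the element $\langle\theta_\chi,\beta\rangle$ has distance at least $\delta/p$ from $0$ in $\mathbb R/\Z$. A Serre weight $\sigma$ is $\delta$-generic if $\chi_\sigma$ is.
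\end{Definition}

For each such $\beta$, the homomorphism $\chi\mapsto\langle\theta_\chi,\beta\rangle$ has image of order at least $(p-1)/\delta$. So the proportion of characters which are not $\delta$-generic is $O(1/p)$, with a constant depending only on $\delta$ and $\dim G^{\rm ad}$.

Let $K=K_pK^p$ be neat. We always assume that our representations of $K_p$ are trivial on the intersection of $K$ with the rational center, so that they define local systems on $\Sh_K(\mathbb C)$. This is automatic for Hodge type.

\subsection{}
We prove the following.

\begin{Theorem}\label{main}
For every $n$ there is an integer $\delta$ with the following property. Let $(\mathbf G,X)$ be of abelian type, without factors of type $D^{\mathbb H}$, and with $\dim\mathbf G^{\rm ad}\leq n$. Let $p$ be a prime, $K_p$ a parahoric subgroup and $\sigma$ a $\delta$-generic Serre weight of $K_p$. Then
\[
H^i(\Sh_K(\mathbb C),\sigma)=0\ \text{ for } i<d,\qquad H^i_c(\Sh_K(\mathbb C),\sigma)=0\ \text{ for } i>d.
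\]
\end{Theorem}

\begin{Corollary}\label{cor}
Keep these assumptions. Let $\tau$ be a continuous representation of $K_p$ on a finite free module over the ring of integers of a $p$-adic field. Suppose that all Jordan--H\"older factors of $\tau\otimes k$ are $\delta$-generic.

a) $H^i(\Sh_K(\mathbb C),\tau)=0$ for $i<d$, and $H^d(\Sh_K(\mathbb C),\tau)$ is torsion-free.

b) If $\Sh_K$ is compact, the cohomology of $\tau$ is concentrated in degree $d$. Every system of unramified prime-to-$p$ Hecke eigenvalues in the cohomology of a factor of $\tau\otimes k$ lifts to $H^d(\Sh_K(\mathbb C),\tau\otimes\overline\Q_p)$.
\end{Corollary}

A given group ramifies at only finitely many primes, so it is essential that $\delta$ depends only on the dimension. For example, take the setting of \cite{Z}, but with any signature $(r,s)$: the prime $p$ ramifies in an imaginary quadratic field, and $K_p$ is the parahoric attached to a selfdual lattice in a split hermitian space. A Serre weight has a highest weight $(a_1,\dots,a_h)$ for ${\rm SO}_{r+s}(\mathbb F_p)$, with $h=\lfloor (r+s)/2\rfloor$. The theorem applies as soon as $\sum b_ia_i$ has distance at least $\delta$ from $(p-1)\Z$ for all nonzero integer vectors with $|b_i|\leq\delta$. Here $\delta$ depends only on $r+s$. Other examples are Hilbert--Siegel varieties at ramified primes and varieties with $p$-adic uniformization.

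The main case is the following.

\begin{Theorem}\label{hodge}
For every $g$ there is an integer $\delta$ with the following property. Suppose that $(\mathbf G,X)$ embeds in the Siegel datum of genus $g$, that $\mathbf G^{\rm der}$ is simply connected, and that there is no factor of type $D^{\mathbb H}$. If $\chi$ is a $\delta$-generic character of $I$ and $K^p$ is sufficiently small, then $H^i(\Sh_{IK^p}(\mathbb C),\chi)=0$ for $i<d$.
\end{Theorem}

The idea is as follows. On a suitable semi-stable model, the local system of $\chi$ has generic monodromy around every intersection of two components of the special fiber. Up to a small error, its $\cO^+/p$-cohomology is therefore divisible by a definite power of $p$ away from the components. The Hodge--Tate period map gives an ample divisor which stays away from the components in the same sense. Below the middle degree, restriction to this divisor is both injective and divisible, so the cohomology is zero.

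The paper is organized as follows. In \S\ref{prelim} we introduce lattice chains. In \S\ref{chart} we deform the local model to a scheme with a $\Gm$-action and describe it near a fixed point. In \S\ref{resol} we construct the resolution, and in \S\ref{toric} we make a local cohomology computation. In \S\ref{models} we transfer these results to integral models. The ample divisor is constructed in \S\ref{divisor}, and the theorems are proved in \S\ref{appl}.

\section{Preliminaries: local models and lattice chains}\label{prelim}

Until the end of \S\ref{divisor}, $(\mathbf G,X)$ is as in Theorem \ref{hodge}, with symplectic space $V$ of dimension $2g$. Note that $G$ contains the scalars. We assume that $p$ is large in terms of $g$.

\subsection{The local model}
Let $W=W(k)$. Over $\breve\Q_p=W[1/p]$ the group $G$ is quasi-split. The Galois group of its splitting field permutes the weights of $V$ faithfully, so its order $e$ divides $(2g)!$. Set
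\[
N=4ge,\qquad m=gN(N-1),\qquad c_0=\frac1{64gN^3},\qquad \tau_0=\frac1{4N}.
\]
It will be enough that $p-1>1/c_0$. Let $L=\breve\Q_p(\varpi)$ with $\varpi^N=p$. Its Galois group is generated by $\gamma$, with $\gamma\varpi=\zeta\varpi$, and $L$ splits $G$. Let $C$ be the completion of an algebraic closure $\overline L$. We normalize $\val(\varpi)=1$, so that $\val(\zeta_p-1)=N/(p-1)$. We fix compatible rational powers of $\varpi$.

A pinning of $G_{\breve\Q_p}$ gives a split $W$-form $H_0$ of $G_L$ which is stable under $\gamma$. Choose a basis of the space of highest weight vectors of $V_L$ which consists of weight vectors, is permuted by $\gamma$, and is fixed by $\gamma^e$. It generates under $H_0$ a $\gamma$-stable $W$-form $\sV_0$ of $V_L$. Let $\eta$ be the sum of the positive coroots and put
\[
\sV=\eta(\varpi)\sV_0,\qquad H=\eta(\varpi)H_0\eta(\varpi)^{-1}.
\]
Then $H$ is a closed subgroup of ${\rm GL}(\sV)$ by \cite[Cor. 1.3]{PY}. The element $\gamma$ acts $W$-linearly on $\sV$ and normalizes $H$, and $\gamma^e$ acts by $\eta(\zeta^e)$. Since $0<|\langle\alpha,\eta\rangle|<4g$ for every root $\alpha$, the group $(H^\gamma)^\circ$ is a torus. By tame descent (cf. \cite[\S2]{KPZ}), the neutral component of $({\rm Res}_{O_L/W}H)^\gamma$ is therefore an Iwahori group scheme. After conjugating by $G(\breve\Q_p)$, we can assume that it is $\cG_W$. Then $(H_k^\gamma)^\circ=S_k$.

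Let $\sV_j$, for $j\in\Z/N$, be the $\zeta^{-j}$-eigenspace of $\gamma$. The lattices
\[
\Lambda_i=\bigoplus_{j=i}^{i+N-1}\varpi^j\sV_j\subset V\otimes\breve\Q_p\qquad(i\in\Z)
\]
are stable under $\cG_W$, which acts on $\Lambda_i/\Lambda_{i+1}=\sV_i\otimes k$ through $S_k$. The same recipe for $\sV^\vee$ gives the dual lattices, up to renumbering.

Let $\cF\subset{\rm Gr}(g,\sV)$ be the flag variety of $H$ which parametrizes Hodge filtrations. Let $\Mloc$ be the base change to $O_L$ of the local model for $\cG$; see \cite[\S3]{KPZ}. It is normal, flat and projective, with generic fiber $\cF_L$. By functoriality of local models \cite{AGLR}, it maps to the Grassmannian of every $\cG_W$-stable lattice. The map $\Mloc\to\prod_{0\leq i<N}{\rm Gr}(g,\Lambda_i)_{O_L}$ is finite, because $\cG(W)$ has finite index in the stabilizer of $\Lambda_\bullet$. Thus $\Mloc$ is the normalization of the closure of $\cF_L$ in this product.

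\subsection{Chains}
A \emph{chain} over $O_L$ or $O_C$ is a sequence of lattices $Q_i\supset Q_{i+1}$ in a vector space of dimension $g$, with $Q_{i+N}=pQ_i$. For example, $F\in\cF(C)$ gives the chain $Q(F)$ of the images of $\Lambda_i\otimes O_C$ in $V_C/F$. We regard a chain as the module $Q=\bigoplus_{0\leq i<N}Q_i$ with the endomorphism $v$ induced by the inclusions, so that $v^N=p$. The dual chain corresponds to $Q^\vee$ with the transposed endomorphism.

For rational $\tau\in[0,1]$ put
\[
Q(\tau)=O_C[v/\varpi^\tau]\cdot Q,\qquad \phi_Q(\tau)={\rm length}\,(Q(\tau)/Q(0)),
\]
where $O_C/x$ has length $\val x$. If $(x_i)$ is a basis of $Q$, then
\begin{equation}\label{minors}
\phi_Q(\tau)=\max_B\Big(\tau\sum_{(i,j)\in B}j-\val\det(v^jx_i)_{(i,j)\in B}\Big),
\end{equation}
where $B$ runs over sets of $gN$ pairs with $0\leq j<N$. So $\phi_Q$ is convex and piecewise linear, with slopes in $\{0,\dots,m\}$. Let $s_j(Q)$ be the length of the interval on which the slope is $j$, and put $\ell(Q)=\max_js_j(Q)$.

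\begin{Lemma}\label{vertex}
Let $Q$ be a chain over $O_L$ with $s_w(Q)=1$. Then $Q/vQ\cong\bigoplus_\beta O_L/\varpi^{n_\beta}$ with $\sum_\beta\binom{n_\beta}2=w$.
\end{Lemma}

\begin{proof}
Lift generators of the Jordan blocks of $v$ on $Q/\varpi$ to elements $x_\beta$, and let $n_\beta$ be the sizes of the blocks. For $\tau\leq1/N$, the vectors $(v/\varpi^\tau)^jx_\beta$ with $j<n_\beta$ form a basis of $Q(\tau)$. Hence $w=\sum\binom{n_\beta}2$. Put $u=v/\varpi$. Since $\phi_Q(1)=w$, the $u^jx_\beta$ with $j<n_\beta$ form a basis of $Q(1)$. Let $c_{\alpha\beta}$ be the coefficient of $x_\alpha$ in $u^{n_\beta}x_\beta$. Then $\det(c_{\alpha\beta})=\pm\det u$, which is a unit because $u^N=1$. The module $Q/vQ$ has generators $x_\alpha$ and relations $\varpi^{n_\beta}\sum_\alpha c_{\alpha\beta}x_\alpha$.
\end{proof}

\begin{Lemma}\label{dual}
Let $Q$ and $R$ be chains over $O_C$ with $\ell(Q)\geq1-c_0$ and $(\zeta_p-1)Q^\vee\subset R\subset Q^\vee$. Then $\phi_R$ is differentiable at $\tau_0$.
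\end{Lemma}

\begin{proof}
Let $\phi_Q$ be linear on $[a,b]$, with $a\leq c_0$ and $b-a\geq1/2$. Put $Q'=Q(a)$ and $v'=v/\varpi^a$. A set $B$ which attains the maximum in \eqref{minors} at an interior point of $[a,b]$ does so on all of $[a,b]$. It gives a basis $e_\alpha$ of $Q'$ and integers $d_\alpha$ such that $e_\alpha\in v'^{d_\alpha}Q'$ and the $\varpi^{-(b-a)d_\alpha}e_\alpha$ form a basis of $Q(b)$. We have $v'^jQ'\subset\varpi^{j(b-a)}Q(b)$. Hence the image of $v'^j$ on $Q'/\varpi^{1/2}$ is the direct summand spanned by the $e_\alpha$ with $d_\alpha\geq j$.

It follows that the images of the $v'^j$ on $Q'^\vee/\varpi^{1/2}$ form a flag of direct summands. Using a basis adapted to this flag, we see that $\phi_{Q'^\vee}$ is linear on $[a,a+1/(2N)]$. This interval contains $[\tau_0-h,\tau_0+h]$, where $h=1/(8N)$.

Both $Q'^\vee$ and $R$ lie between $\varpi^{Nc_0}Q^\vee$ and $Q^\vee$. So $\phi_R-\phi_{Q'^\vee}$ takes values in an interval of length $2gN^2c_0$, and
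\[
\phi_R(\tau_0-h)-2\phi_R(\tau_0)+\phi_R(\tau_0+h)\leq4gN^2c_0<h.
\]
Since $\phi_R$ is convex with integer slopes, it has no break at $\tau_0$.
\end{proof}

\section{An affine chart}\label{chart}

We now replace $\varpi$ by a variable $t$, in the spirit of \cite{PZ}. Let $\gamma$ act on $\sV[v]$ with $\gamma v=\zeta v$. Its eigenspaces are $\sV[v]_i=\bigoplus_{j\geq0}v^j\sV_{i+j}$. To a point $(t,F)$ of $\Gm\times\cF$ attach the $\gamma$-stable lattice
\[
\cL(t,F)=\bigoplus_{i\in\Z/N}\{f\in\sV[v]_i: f(t)\in F\}=\{f: f(\zeta^at)\in\gamma^{-a}F\text{ for all }a\}.
\]
It contains $(v^N-t^N)\sV[v]$. Its quotient is locally free of rank $gN$ and is generated by $\bigoplus_{j<N}v^j\sV$. The Pl\"ucker coordinates of this quotient give an embedding
\[
\Gm\times\cF\hookrightarrow\A^1_W\times\mathbb P\Big(\bigoplus_{w=0}^m\mathbb E_w\Big),
\]
where $w$ is the total degree in $v$. Let $M$ be the closure of the image.

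The action $c\cdot(t,F)=(ct,F)$ of $\Gm$ extends to $M$, with $c$ acting on $\mathbb E_w$ by $c^w$. On lattices it is $f(v)\mapsto f(v/c)$. A function $a$ has \emph{weight} $n$ if $a(cy)=c^na(y)$. A fixed point has $t=0$ and lies in some $\mathbb P(\mathbb E_w)$; we call $w$ its \emph{weight}. The fiber of $M$ at $t=\varpi$ lies in $\prod{\rm Gr}(g,\Lambda_i)_{O_L}$, via $f\mapsto\varpi^if(\varpi)$.

Let $\xi=v^nx$ be $\gamma$-invariant, with $n\geq1$ and $x\in\mathfrak h={\rm Lie}\,H$. Then $\xi$ acts infinitesimally on lattices and preserves $\Gm\times\cF$, where it acts by $t^nx$. So it defines a vector field on $M$.

\begin{Proposition}\label{affine}
a) The set of $\Gm$-fixed points in $M(k)$ is finite.

b) Each fixed point $z$ has a $\Gm$-stable affine open neighbourhood $U_z\subset M$ which contains no other fixed $k$-point and has the following properties. Some Pl\"ucker coordinate $P_z$, of the same weight as $z$, vanishes nowhere on $U_z$. There are functions $a_1,\dots,a_l$ of weights $-n_1,\dots,-n_l<0$ which, together with the functions of nonnegative weight, generate the ring $\cO(U_z)$. There are vector fields $\xi_1,\dots,\xi_l$ as above such that $\det(\xi_ia_{i'})$ is a unit on $U_z$.
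\end{Proposition}

\begin{proof}
Near $v=\zeta^at$, the lattice $\cL(t,F)$ is $\mu_a(v-\zeta^at)\sV[v]$ for a cocharacter $\mu_a$ of $H$. It is therefore a point of the Beilinson--Drinfeld Grassmannian of $H$, which is closed in that of ${\rm GL}(\sV)$. Hence the fiber $M_0$ of $M_k$ over $t=0$ is a subscheme of the $\gamma$-fixed locus in the affine Grassmannian of $H_k$, and $\Gm$ acts on it by loop rotation.

A point fixed by loop rotation is $\lambda(v)\sV_k[v]$ for a cocharacter $\lambda$ of $H_k$. The possible $\lambda$ form a torsor under the unipotent radical of a parabolic subgroup. Since $p\nmid N$, we can choose $\lambda$ fixed by $\gamma$, so $\lambda\in X_*(S)$. Its weights on $\sV_k$ lie in $[0,N]$. This proves (a).

The tangent space of $M_0$ at $z$ lies in $(\mathfrak h((v))/{\rm Ad}\lambda(v)\,\mathfrak h[[v]])^\gamma$. The function dual to $v^nx$ has weight $-n$, and $t$ has weight $1$. So the negative part of the cotangent space of $M_k$ at $z$ is dual to the span of the values of the fields $\xi$. Take a homogeneous coordinate $P_z$ with $P_z(z)\neq0$, and let $A$ be the graded ring of functions on $\{P_z\neq0\}$. Choose homogeneous $a_i\in A$ and fields $\xi_i$ which give dual bases of these two spaces. Then $\det(\xi_ia_{i'})$ has weight $0$ and is nonzero at $z$.

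Let $\mathfrak m$ be the ideal of $z$, and $A'$ the subring generated by the $a_i$ and $A_{\geq0}$. Then $A_n=A'_n+(\mathfrak m^r)_n$ for all $n$ and $r$. The $A_0$-module $A_n$ is finite, and Krull's intersection theorem in $A/\mathfrak m_0A$ gives $(\mathfrak m^r)_n\subset\mathfrak m_0A_n$ for large $r$. By Nakayama's lemma, $A=A'$ after localizing at $\mathfrak m_0$, hence after inverting one element of $A_0\smallsetminus\mathfrak m_0$. Finally, $A_0$ separates the fixed points. This proves (b).
\end{proof}

Let $F\in\cF(C)$ and write $\phi_F$, $s_j(F)$ for the invariants of $Q(F)$. The point $(\varpi^{1-\tau},F)$ extends to $y(\tau)\in M(O_C)$. If $\sum P_w$ is a primitive Pl\"ucker vector of $y(0)$, then $\sum\varpi^{-w\tau}P_w$ is a Pl\"ucker vector of $y(\tau)$, and $\phi_F(\tau)=\max_w(w\tau-\val P_w)$. We obtain:

\begin{Corollary}\label{slope}
For rational $0<\tau<1$, the function $\phi_F$ is differentiable at $\tau$ with slope $w$ if and only if $y(\tau)$ reduces to a fixed point of weight $w$. \qed
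\end{Corollary}

This section applies equally to $\sV^\vee$ and the flag variety of Hodge--Tate filtrations.

\section{A resolution for the local model}\label{resol}

We say that an $O_L$-scheme $\cY$ of finite type is \emph{semi-stable with parameters} $(\rho_j)_{j\in J}$ if it is regular and flat, $\prod\rho_j=\varpi$, and the $\rho_j$ which vanish at any given point are part of a regular system of parameters there. We write $\cY_\eta$ for the adic generic fiber over $C$ of the $p$-adic completion of $\cY$.

\begin{Theorem}\label{resolution}
The space $\cF_C^{\rm ad}=\Mloc_\eta$ has a finite cover by quasi-compact open subsets with the following property. For each finite intersection $\Omega$ of these, there are a semi-stable scheme $\cY$ with parameters $(\rho_j)_{j\in J}$, $J\subset\{0,\dots,m\}$, and a morphism $\cY\to\Mloc$ such that:

a) $\cY_\eta\to\Omega$ is a torsor under a finite group of order prime to $p$;

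b) on $\cY(O_C)$ we have $s_j=\val\rho_j$ for $j\in J$, and $s_j=0$ for $j\notin J$.
\end{Theorem}

The schemes $\cY$ are charts of a stack $[Y/\mathbb T]$ of broken $\Gm$-orbits in $M$. We obtain it by a sequence of weighted blow-ups, each modeled on Drinfeld's interpolation of a $\Gm$-action \cite{Dr}.

\begin{proof}
\emph{Step 1: construction.} For $j=m+1,m,\dots,0$ we construct a $W$-scheme $Y_j$ with a smooth map $(\rho_j,\dots,\rho_m):Y_j\to\A^{m+1-j}$. The locus where all $\rho_i$ are invertible will be $\Gm^{m+1-j}\times\cF$, and the following data will extend from this locus to $Y_j$:
\begin{enumerate}
\item the map $y_j=(\rho_j\cdots\rho_m,F)$ to $M$;
\item the vector field $(\rho_j\cdots\rho_m)^nx$ along $\cF$, for each $\xi=v^nx$;
\item the action of $\Gm^{m+1-j}$.
\end{enumerate}
The field in (2) lifts $\xi$ along $y_j$ and kills the $\rho_i$.

Put $Y_{m+1}=\cF$. Given $Y_{j+1}$ and a fixed point $z$ of weight $j$, let
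\[
Y_j^z=\{(q,\rho_j,a')\in y_{j+1}^{-1}(U_z)\times\A^1\times\A^l:\ a_i(y_{j+1}(q))=\rho_j^{n_i}a_i'\text{ for all } i\}.
\]
By (2) and Proposition \ref{affine}, the Jacobian criterion shows that $Y_j^z$ is smooth over $\A^{m+1-j}$. Its locus $\rho_j\neq0$ is open in $Y_{j+1}\times\Gm$. Define $Y_j$ by gluing all the $Y_j^z$ to $Y_{j+1}\times\Gm$ along these loci.

On $Y_j^z$ we have $a_i(y_j)=a_i'$, and $f(y_j)=\rho_j^nf(y_{j+1})$ for $f$ of weight $n\geq0$. So $y_j$ extends to a map $Y_j^z\to U_z$. The field in (2) is $\rho_j^n$ times the previous one on functions of $q$, and it sends $a_i'$ to the regular function $(\xi a_i)(y_j)$. So it extends. The action extends because the $a_i$ are homogeneous.

Let $Y\subset Y_0\otimes O_L$ be given by $\rho_0\cdots\rho_m=\varpi$. It is semi-stable with parameters $\rho_j$. As $Y$ is normal, $y_0$ lifts to $Y\to\Mloc$. This map is invariant under the torus $\mathbb T=\{(c_j):\prod c_j=1\}$, and $Y_L\to\cF_L$ is a $\mathbb T$-torsor.

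\emph{Step 2: points.} We claim that
\begin{equation}\label{points}
Y(O_C)=\Big\{(F,\rho):F\in\cF(C),\ \prod\rho_j=\varpi,\ \val\rho_j=s_j(F)\text{ for all }j\Big\}.
\end{equation}
Take an $O_C$-point with $\val\rho_j>0$. It maps to some $Y_j^z$. If $0<\val c<\val\rho_j$, then $c\cdot y_{j+1}\in U_z(O_C)$, and the $a_i$ and all functions of positive weight vanish at its reduction. So the reduction is fixed and equals $z$. By Corollary \ref{slope}, $\phi_F$ has slope $j$ on an interval of length $\val\rho_j$. These lengths add up to $1$, so $\val\rho_j=s_j(F)$ for all $j$. Also $F$ determines $z$, so $(F,\rho)$ determines the point.

Conversely, let $(F,\rho)$ be in the right hand side, and suppose that it extends to $Y_{j+1}(O_C)$. If $\rho_j$ is a unit, it extends to $Y_j$. Otherwise let $z$ be the reduction of $y(\tau)$ inside the interval where $\phi_F$ has slope $j$. The Pl\"ucker vectors show that $z$ lies in the closures of the $\Gm$-orbits of the reductions of $y_j$ and $y_{j+1}$. So both points lie in $U_z(O_C)$, and $a_i'=a_i(y_j)$ gives an extension to $Y_j^z$. This proves \eqref{points}.

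\emph{Step 3: slices.} Choose a nonempty $J$, and for $j\in J$ a fixed point $z_j$ of weight $j$. Let $Y'\subset Y$ be the open subset which maps to $Y_j^{z_j}$ for $j\in J$ and on which $\rho_j$ is a unit for $j\notin J$. These finitely many $\mathbb T$-stable subsets cover $Y_k$.

For consecutive $j<j'$ in $J$, the points $y_{j+1}$ and $y_{j'}$ differ by a unit scalar. So $(P_{z_{j'}}/P_{z_j})(y_{j'})$ is a unit on $Y'$, and $\mathbb T$ acts on it by $(c_{j'}\cdots c_m)^{j'-j}$. Together with the $\rho_j$ for $j\notin J$, we get $m$ units. Their characters define an isogeny $\mathbb T\to\Gm^m$ whose kernel $\Delta$ has order $\prod(j'-j)$, which is prime to $p$. Let $\cY\subset Y'$ be the locus where these units equal $1$. Then $\mathbb T\times\cY\to Y'$ is a $\Delta$-torsor, so $\cY$ is semi-stable with parameters $(\rho_j)_{j\in J}$.

The map $\cY_\eta\to\cF^{\rm ad}_C$ is \'etale. By \eqref{points}, its nonempty fibers over $C$-points are $\Delta$-torsors. Hence it is a $\Delta$-torsor over a quasi-compact open subset, whose $C$-points are the image of $Y'(O_C)$. The same holds for every $\mathbb T$-stable open subset of $Y'$. Since $Y(O_C)\to\cF(C)$ is a $\mathbb T(O_C)$-torsor, passing to these images preserves unions and intersections. The theorem follows.
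\end{proof}

\section{A computation on semi-stable schemes}\label{toric}

Let $\cY$ be semi-stable with parameters $\rho_j$. Let $\LL$ be a rank one $k$-local system on $\cY_L$. It has finite order prime to $p$. By Abhyankar's lemma it is, \'etale locally on $\cY$, the Kummer local system of $\prod\rho_j^{\theta_j}$. We call $\theta_j\in\Q/\Z$ its \emph{exponent} along the corresponding component of $\cY_k$.

Let $\varepsilon\in\Z[1/p]$ with $0<\varepsilon<1$, and let $\cJ\subset\cO^+$ be the \'etale sheaf on $\cY_\eta$ of functions $f$ with
\[
\val f\geq E:=\varepsilon\,(1-\max_j\val\rho_j).
\]
We have $p\in\cJ$, and we take tensor products over $k\subset O_C/p$.

\begin{Proposition}\label{local}
Suppose that the exponents along any two distinct components which meet have distance at least $\varepsilon$ in $\mathbb R/\Z$. Then $H^i(\cY_\eta,\LL\otimes\cO^+/\cJ)$ is killed by $(\zeta_p-1)^{2(i+1)}$.
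\end{Proposition}

\begin{proof}
We follow the method of Faltings, as in \cite[\S\S4--5]{S1}. By the Leray spectral sequence for the specialization map, it is enough to show that the cohomology is almost killed by $\zeta_p-1$, \'etale locally on $\cY$. So assume that $\cY={\rm Spec}\,R$ is \'etale over
\[
P=O_L[\rho_j\ (j\in J),\,x_1^{\pm1},\dots,x_r^{\pm1}]/(\textstyle\prod\rho_j-\varpi),
\]
that all components meet, and that $\LL$ is the Kummer system of $\rho^\theta$.

Let $\Pi$ be the simplex $\{s_j\geq0,\ \sum s_j=1\}$. For nonempty $A\subset J$, let $\Pi_A\subset\Pi$ be the set where $s_j$ is maximal for all $j\in A$. Its preimage under $(\val\rho_j)_j$ is a rational subset. These subsets are the intersections in a cover of $\cY_\eta$ indexed by $J$. After adjoining all $p$-power roots of the $\rho_j$ and $x_i$, each of them becomes affinoid perfectoid, with $\cJ$ generated by a monomial. The same holds after adjoining the roots which trivialize $\LL$. So the cohomology is almost computed by the \v Cech complex of sections, followed by the continuous cohomology of $\Z_p^{|J|-1+r}$. This complex is obtained from the one for $P$ by the flat base change $P/p\to R/p$. We can therefore take $R=P$.

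The \v Cech complex is now a direct sum over monomials $\rho^\kappa x^n$. Here $n\in\Z[1/p]^r$ and $\kappa\in\theta+\Z[1/p]^J$, and $\kappa$ is taken modulo constant vectors. The term for $A$ is $P_A(\kappa)/\cJ_A(\kappa)$, where
\begin{align*}
P_A(\kappa)&=\{c\in C:\val c+\langle\kappa,s\rangle\geq0\text{ on }\Pi_A\},\\
\cJ_A(\kappa)&=\{c\in C:\val c+\langle\kappa,s\rangle\geq E(s)\text{ on }\Pi_A\}.
\end{align*}
The group acts on each summand by a character. If the character is nontrivial, $\zeta_p-1$ kills the cohomology. If it is trivial, then $\kappa_j-\kappa_{j'}\equiv\theta_j-\theta_{j'}$ modulo $\Z$. We show that the summand is acyclic in this case.

Normalize $\kappa$ so that its smallest entry is $\kappa_{j_0}=0$. By assumption the other entries are at least $\varepsilon$. Hence
\[
\langle\kappa,s\rangle\geq\varepsilon(1-s_{j_0})\geq E(s)\geq0,
\]
with equality at the vertex $j_0$. Thus $P_{\{j_0\}}(\kappa)=\cJ_{\{j_0\}}(\kappa)=O_C$. The functions $\langle\kappa,s\rangle$ and $\langle\kappa,s\rangle-E(s)$ are convex, so they do not increase along a segment directed to this vertex. Such a segment starting in $\Pi_A$ meets $\Pi_{A\cup\{j_0\}}$. So adding $j_0$ to a nonempty $A$ changes neither $P_A(\kappa)$ nor $\cJ_A(\kappa)$. The \v Cech complex is therefore quasi-isomorphic to its term for $\{j_0\}$, which is zero.
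\end{proof}

\section{Integral models}\label{models}

\subsection{The local model diagram}
Write $\Sh=\Sh_{IK^p}$. The group $G$ is tamely ramified, its derived group is simply connected, and it is non-exceptional in the sense of \cite{KPZ}. By \cite[\S\S6.1, 7]{KPZ} and \cite[Thm. 4.3.6]{DHKZ}, $\Sh_L$ has a normal flat model $\cS$ over $O_L$, finite over a Siegel moduli scheme, with a diagram
\[
\cS\longleftarrow\widetilde\cS\longrightarrow\Mloc .
\]
The left map is a $\cG$-torsor, the right map is smooth and equivariant, and the diagram is the one attached to the $\cG$-shtuka on $\cS$.

We use the last property only at points $y\in\cS(O_{L'})$, with $L'/L$ finite, where it says the following. The crystalline representation $r_y:{\rm Gal}(\overline L/L')\to I$ has a Breuil--Kisin module, which is a $\cG$-torsor $\mathcal P_y$ over $W[[u]]$ with a Frobenius \cite[\S3.3]{KP}. The fiber of $\widetilde\cS$ at $y$ is $\varphi^*\mathcal P_y\otimes O_{L'}$, and its map to $\Mloc$ is given by the Hodge filtration.

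The $\Lambda_i$ are defined over some $\Z_{p^f}$. Choose a number field $E'$ of degree $f$ in which $p$ is inert. We then get $I$-stable lattices in $(V\otimes E')_{\Q_p}$, hence a chain of isogenous abelian schemes $A_i$ on $\Sh$ with an action of $O_{E'}$. These extend over $\cS$. Indeed, they extend over a normal proper modification $\cS'\to\cS$, namely the normalization of the graph of their moduli maps. By the previous paragraph, the bundles ${\rm Lie}\,A_i$ on $\cS'$ come from the tautological quotient bundles on $\Mloc$ of the Frobenius conjugates of the $\Lambda_i$; this can be checked at $O_{L'}$-points. So they are pulled back from $\cS$. The Hodge bundle is ample on Siegel moduli, so $\cS'\to\cS$ is finite, hence an isomorphism.

We can thus use a Hodge embedding which has all the $A_i$ as factors. Let $\overline\cS$ be the toroidal compactification of \cite[Thm. 4.1.5]{MP}, for a smooth projective cone decomposition. The $A_i$ extend to semi-abelian schemes over $\overline\cS$. Let $Q_i$ be the summand of ${\rm Lie}\,A_i$ on which $O_{E'}$ acts through $\Z_{p^f}\subset W$. This chain of vector bundles agrees on $\widetilde\cS$ with the tautological quotient chain of $\Mloc$.

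A \emph{chart} is an affine scheme $\cU$ with smooth maps to $\overline\cS$ and to $\A^b\times\Mloc$, such that the boundary is the preimage of the coordinate hyperplanes and the two chains of bundles on $\cU$ are isomorphic.

\begin{Lemma}\label{charts}
The images of charts cover $\overline\cS_k$.
\end{Lemma}

\begin{proof}
Over $\cS$ we use $\widetilde\cS$. By \cite{MP}, the completion of $\overline\cS$ at a boundary point is that of a scheme $\A^b\times\mathcal C$ at a point $(0,c)$. The boundary is given by the coordinate hyperplanes, and the Raynaud extensions of the $A_i$ are pulled back from $\mathcal C$. By rigidity so are their homomorphisms. Hence the chain $Q_\bullet$ is pulled back from $\mathcal C$. By Artin approximation, these statements about the boundary and the chain hold on a common \'etale neighbourhood $\cU_1$.

The image of $\cU_1$ is open, so it contains a point $(x,c)$ with $x\in\Gm^b(k)$. This point comes from the interior $\cS$. Hence there is a scheme $\cU_2$, smooth over both $\mathcal C$ and $\Mloc$ and compatible with the chains, whose image contains $c$. Now $\cU_1\times_{\mathcal C}\cU_2$ is smooth over $\overline\cS$ and \'etale over $\A^b\times\cU_2$. Its affine open subsets are charts.
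\end{proof}

\subsection{Tame inertia}
Let $\LL$ be the local system on $\Sh_L$ defined by $\chi$. The next lemma is a pointwise version of the description of $\Gamma_1(p)$-covers proposed by Pappas and Rapoport \cite{PR}.

\begin{Lemma}\label{inertia}
To each $y\in\cS(O_L)$ one can attach $\nu_y\in X_*(S)$ such that:

a) $\LL_y$ is the Kummer character of $\varpi^{\pm\langle\theta_\chi,\nu_y\rangle}$, with a sign independent of $y$;

b) for any $y,y'$ we have $\nu_y-\nu_{y'}\in X_*(S^{\rm sc})$ and $\|\nu_y-\nu_{y'}\|\leq2N$;

c) if $s_j(Q_y)=1$ and $s_{j'}(Q_{y'})=1$ with $j\neq j'$, then $\nu_y\neq\nu_{y'}$.
\end{Lemma}

\begin{proof}
Form $\mathcal P_y$ using the uniformizer $\varpi$, and trivialize it. Reducing its Frobenius modulo $p$ and projecting to $S$ gives an element of $S(k((u)))$. Write this element as $\nu_y(u)^{-1}$ times an element of $S(k[[u]])$. The push-out of $r_y$ to $S(\mathbb F_p)$ is tame. Under the field of norms it corresponds to the fiber of the Lang isogeny of $S$ over this element. The Lang isogeny is surjective on $S(k[[u]])$ and acts on cocharacters by $\Phi-1$. This gives (a).

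The module $Q_{i,y}^\vee$ is the cokernel of Frobenius on $\mathcal P_y\times^\cG\Lambda_i^\vee$ (see \cite[Thm. 3.3.2]{KP}). The group acts on $\Lambda_{i+1}^\vee/\Lambda_i^\vee$ through $S$. So the snake lemma gives
\[
Q_y/vQ_y\cong\bigoplus_aO_L/\varpi^{\langle a,\nu_y\rangle},\qquad 0\leq\langle a,\nu_y\rangle\leq N,
\]
where $a$ runs over the weights of $S$ on $\sV_k$, with multiplicity. This gives the bound in (b). If $s_j(Q_y)=1$, then $j=\sum_a\binom{\langle a,\nu_y\rangle}2$ by Lemma \ref{vertex}, which gives (c).

The images of $r_y$ and $r_{y'}$ in $G^{\rm ab}(\Q_p)$ are crystalline with the same Hodge cocharacter. Their ratio is unramified, hence trivial. So $\nu_y$ and $\nu_{y'}$ have the same image in $X_*(G^{\rm ab})$. This completes (b).
\end{proof}

\subsection{A bound for the cohomology}
Let $\overline\Sh=\overline\cS_C$, let $\jmath:\Sh_C\to\overline\Sh$ be the inclusion, and put $\cK=R\jmath_*\LL$. Assume that $\chi$ is $\delta$-generic with $\delta\geq2N$, and put $\varepsilon=\delta/p$. By \eqref{minors}, the function
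\[
E(y)=\varepsilon\,(1-\ell(Q_y))
\]
is locally on $\overline\Sh^{\rm ad}$ a rational multiple of the valuation of a unit. Let $\cJ\subset\cO^+$ be the sheaf of functions $f$ with $\val f\geq E$. We call an $O_C$-module \emph{small} if it is killed by a power of $\zeta_p-1$ whose exponent is bounded in terms of $g$ alone.

\begin{Proposition}\label{small}
The module $H^i(\overline\Sh^{\rm ad},\cK\otimes\cO^+/\cJ)$ is small for $i<d$.
\end{Proposition}

\begin{proof}
All spectral sequences below lie in the first quadrant, so they preserve smallness in degrees less than $d$.

The monodromy around the boundary is unipotent, so its image in $S(\mathbb F_p)$ is trivial. Thus $\LL$ extends to $\overline\cS_L$. On a chart $\cU$, the sheaf $R^q\jmath_*\LL$ is a sum of restrictions of $\LL$ to intersections $\mathcal D$ of $q$ coordinate hyperplanes. By Lemma \ref{charts}, every sufficiently small \'etale neighbourhood in $\overline\cS$ is a retract, over $\overline\cS$, of a chart. Using the Leray spectral sequence for the specialization map, we reduce to showing that $H^i(\mathcal D_\eta,\LL\otimes\cO^+/\cJ)$ is small.

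Pull back the cover of Theorem \ref{resolution}. By the \v Cech spectral sequence and part (a) of that theorem, we can replace $\mathcal D$ by $\mathcal D\times_{\Mloc}\cY$. This scheme is semi-stable with parameters $\rho_j$. By part (b), $\cJ$ is the sheaf of \S\ref{toric}.

It remains to check the hypothesis of Proposition \ref{local}. The exponents are the same as on $\cU\times_{\Mloc}\cY$. Take a component of $\{\rho_j=0\}$ in the latter scheme, and an $O_L$-point which reduces to a general point of it. Its image $y$ lies in $\cS(O_L)$ and has $s_j(Q_y)=1$. By Lemma \ref{inertia}(a), the exponent along this component is $\pm\langle\theta_\chi,\nu_y\rangle$. Two distinct components which meet have different indices $j$. By Lemma \ref{inertia}(b), (c) and the genericity of $\chi$, their exponents have distance at least $\varepsilon$.
\end{proof}

\section{An ample divisor}\label{divisor}

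Let $\Sh^*$ be the minimal compactification of $\Sh_C$, and $\omega$ its ample Hodge line bundle.

\begin{Proposition}\label{ample}
There is a closed subvariety $Z^*\subset\Sh^*$ with affine complement such that $E\geq\varepsilon c_0$ on the preimage $Z\subset\overline\Sh$ of $Z^*$.
\end{Proposition}

\begin{proof}
\emph{Step 1: periods.} Let $y\in\Sh(\overline L)$, with abelian variety $A$, and choose a trivialization of the $I$-torsor at $y$. The Hodge--Tate sequence gives a surjection $V^\vee_C\to({\rm Lie}\,A)^\vee_C$. Its kernel $F'$ lies in a fixed flag variety of $G$ by \cite[Thm. 2.1.3]{CS}. Let $R$ be the chain of the images of the $\Lambda_i^\vee\otimes O_C$. Then
\[
(\zeta_p-1)Q_y^\vee\subset R\subset Q_y^\vee .
\]
Indeed, the Hodge--Tate map of $A_i$ factors through that of the $p$-divisible group of its Raynaud extension \cite[Prop. III.3.1]{S3}, whose Tate module is a direct summand of $T_pA_i$. The cokernel of the latter map is killed by $p^{1/(p-1)}$ \cite[Thm. 3]{Far}.

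Suppose that $\ell(Q_y)\geq1-c_0$. By Lemma \ref{dual}, $\phi_R$ is differentiable at $\tau_0$. Apply Corollary \ref{slope} and Proposition \ref{affine}(a) to $\sV^\vee$. They show that the reduction of $F'$ with respect to the lattice
\[
\Xi=\bigoplus_{j=0}^{N-1}\varpi^{j(1-\tau_0)}(\sV^\vee)_j\otimes O_C
\]
lies in a finite set, which depends neither on $y$ nor on the trivialization. Choose $h\in\wedge^g\Xi$ whose reduction defines a hyperplane avoiding this set. We obtain:
\begin{equation}\label{unit}
\text{if }\ell(Q_y)\geq1-c_0,\text{ then }h\text{ generates the image of }\wedge^g\Xi\text{ in }\omega_y .
\end{equation}

\emph{Step 2: a section at finite level.} The Hodge--Tate map extends to the minimal compactification of the Siegel variety of infinite level, and it gives sections which generate $\omega$ \cite[Thm. III.3.18]{S3}. So $\wedge^g\Xi$ generates an invertible $\cO^+$-submodule $\omega^+\subset\omega$. Functions of finite level are locally dense, so $\omega^+$ and the map $\wedge^g\Xi\to\omega^+/p$ are defined at finite level. Pull them back to the minimal compactification $\Sh'^*$ for a small open normal subgroup of $I$.

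By Raynaud's theory of formal models, there are a flat projective $O_C$-model $\mathcal X$ of $\Sh'^*$ and a line bundle $\cL$ on it which induces $\omega^+$, with a surjection $\wedge^g\Xi\otimes\cO_{\mathcal X}\to\cL/p$. In particular $\cL$ is nef on $\mathcal X_k$. We can take $\mathcal X$ to be an admissible blow-up of a model embedded by a power of $\omega$. Then there are $a>0$ and an effective Cartier divisor $B$ on $\mathcal X$, with $V(p)\subset B\subset V(p^b)$ for some $b$, such that $\cL^a(-B)$ is ample.

We lift a power of $h$ by an argument of Keel \cite{Ke}. By Fujita's vanishing theorem \cite{Fu} on $\mathcal X_k$ and base change, there is $r\geq1$ with $H^1(\mathcal X,\cL^n(-rB))=0$ for all $n\geq ar$. For large $q$, the section $h^{p^q}$ is well defined modulo $p^{q+1}$, hence on $rB$. So there is $s\in H^0(\mathcal X,\cL^{p^q})$ with $s\equiv h^{p^q}$ modulo $p$.

\emph{Step 3: the divisor.} Let $Z^*$ be the image in $\Sh^*$ of the zero locus of $s$. It is the zero locus of the norm of $s$, so its complement is affine. The image of $\{|s|\leq|p|\}$ is an open neighbourhood of $Z^*$, because $\Sh'^*\to\Sh^*$ is a quotient by a finite group. By \eqref{unit}, $\ell(Q_y)<1-c_0$ for all $y\in\Sh(\overline L)$ in this neighbourhood. Every $C$-point of $Z$ is a limit of such points. By continuity $E\geq\varepsilon c_0$ on $Z(C)$, hence on $Z^{\rm ad}$.
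\end{proof}

\section{Application to Shimura varieties}\label{appl}

\subsection{Iwahori level}

\begin{proof}[Proof of Theorem \ref{hodge}]
Since $p>\delta$, our assumptions on $p$ hold if $\delta$ is large in terms of $g$. Let $i<d$, let $U=\Sh^*\smallsetminus Z^*$, and let $\jmath':\Sh_C\to\Sh^*$ be the inclusion. The group $H^i_c(U,R\jmath'_*\LL)$ is dual to $H^{2d-i}(U,\jmath'_!\LL^\vee)$, which is zero by Artin's vanishing theorem. By proper base change,
\[
H^i(\Sh_C,\LL)=H^i(\overline\Sh,\cK)\longrightarrow H^i(Z,\cK)
\]
is therefore injective. By Proposition \ref{ample}, restriction to $Z$ gives maps
\[
H^i(\overline\Sh^{\rm ad},\cK\otimes\cO^+/p)\to H^i(\overline\Sh^{\rm ad},\cK\otimes\cO^+/\cJ)\to H^i(Z^{\rm ad},\cK\otimes\cO^+/\varpi^{\varepsilon c_0}).
\]
We apply the primitive comparison theorem for constructible sheaves on proper varieties \cite[Thm. 3.13]{S2}. It almost identifies the composite with
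\[
H^i(\Sh_C,\LL)\otimes O_C/p\longrightarrow H^i(Z,\cK)\otimes O_C/\varpi^{\varepsilon c_0}.
\]
The image of this map is free over $O_C/\varpi^{\varepsilon c_0}$, of rank $\dim H^i(\Sh_C,\LL)$. By Proposition \ref{small} it is almost killed by $(\zeta_p-1)^{c}$, where $c$ depends only on $g$. If $\delta>2cN/c_0$, then
\[
\varepsilon c_0=\frac{\delta c_0}p>\frac{cN}{p-1},
\]
so the rank is zero. As $N$ is bounded in terms of $g$, the theorem follows.
\end{proof}

Next we prove the vanishing of $H^i$, $i<d$, in Theorem \ref{main} when $K_p=I$. By \cite[2.3.10]{De}, there is a datum $(\mathbf G_1,X_1)$ of Hodge type with the same adjoint datum and with derived group $\mathbf G^{\rm sc}$. Its symplectic space is built from fundamental representations and from quadratic extensions of the totally real fields which define $\mathbf G^{\rm ad}$. So its dimension can be bounded in terms of $n$.

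Let $\Gamma$ be the fundamental group of a component of $\Sh_K(\mathbb C)$. After conjugating $K$, we can assume that this is the neutral component. Choose a small compact open subgroup of $\mathbf G^{\rm sc}(\A_f^p)$ which maps to $K^p$ and is normalized by $K^p$. Together with the Iwahori subgroup at $p$, it defines a congruence subgroup $\Gamma_1\subset\mathbf G^{\rm sc}(\Q)$ which embeds as a normal subgroup of $\Gamma$. The group $\Gamma_1$ is the fundamental group of a component of a Shimura variety of Iwahori level for $\mathbf G_1$. Genericity depends only on the pullback of $\chi$ to $S^{\rm sc}(\mathbb F_p)$, and this pullback extends to a character of the Iwahori subgroup of $\mathbf G_1(\Q_p)$. So $H^i(\Gamma_1,\chi)=0$ for $i<d$ by Theorem \ref{hodge}. The Hochschild--Serre spectral sequence gives the same for $\Gamma$.

\subsection{Parahoric level}
We need a weak form of Jantzen's description of the reduction of a principal series; cf. \cite[Appendix]{He}.

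\begin{Lemma}\label{JH}
There is an integer $c_1$, depending only on $n$, such that for every $\delta$ and every $c_1\delta$-generic $\chi$, all Jordan--H\"older factors of ${\rm Ind}_I^{K_p}\chi$ are $\delta$-generic.
\end{Lemma}

\begin{proof}
The representation is a principal series of $\overline G(\mathbb F_p)$, where $\overline G$ is the reductive quotient attached to $K_p$. Let $SU$ be the Borel subgroup defined by $I$. After passing to a central extension by a torus, we can assume that $\overline G^{\rm der}$ is simply connected. A factor $\sigma$ is then the restriction of a simple module $L(\lambda)$ with $\lambda$ $p$-restricted.

For large $p$, the projective cover $Q$ of $L(\lambda)$ over the Frobenius kernel is a direct summand, as a $\overline G$-module, of the tensor product of the Steinberg module with a restricted simple module. Its character is a sum of characters of baby Verma modules,
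\[
{\rm ch}\,Q=\sum_\kappa e^\kappa\prod_{\alpha>0}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}},\qquad \kappa=w(\lambda+\rho)-\rho+p\nu,
\]
with $w$ in the Weyl group and $\nu$ in the root lattice \cite[II.11.4, II.11.11]{Ja}. The $\nu$ which occur are bounded in terms of $n$.

The module $Q$ is projective over $\overline G(\mathbb F_p)$ and surjects onto $\sigma$. So $\chi$ occurs in its $U(\mathbb F_p)$-coinvariants. On $S(\mathbb F_p)$, the product above is the Brauer character of $k[U(\mathbb F_p)]$, which vanishes nowhere. Hence the coinvariants have character $\sum e^\kappa$, and $\chi$ is the restriction of one of the $\kappa$.

Write $\Phi=p\pi$, $\theta=(\Phi-1)^{-1}\lambda$ and $w'=\pi^{-1}w\pi$. Then
\[
\kappa-(\Phi-1)(w'\theta+\pi^{-1}\nu)=(w\rho-\rho)+(w'-w)\theta+\pi^{-1}\nu .
\]
The right hand side is a combination of roots with bounded coefficients. Therefore $\langle\theta_\chi-w'\theta_{\chi_\sigma},\beta\rangle$ is within $O(\|\beta\|/p)$ of $0$ in $\mathbb R/\Z$. Since $w'$ preserves $X_*(S^{\rm sc})$ and its norm, the lemma follows.
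\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta_0$ be the constant found for Iwahori level. We show by induction on $i<d$ that $H^i(\Sh_K(\mathbb C),\sigma)=0$ if $\sigma$ is $c_1^i\delta_0$-generic. There is an exact sequence
\[
0\to\sigma\to{\rm Ind}_I^{K_p}(w_0\chi_\sigma)\to\sigma'\to0,
\]
where $w_0$ is the longest Weyl element of $\overline G$. The character $w_0\chi_\sigma$ is $c_1^i\delta_0$-generic, so the middle term has no cohomology below degree $d$. For $i>0$, Lemma \ref{JH} and the induction hypothesis give $H^{i-1}(\Sh_K(\mathbb C),\sigma')=0$. The claim follows, and we can take $\delta=c_1^n\delta_0$. Finally $\chi_{\sigma^\vee}=(w_0\chi_\sigma)^{-1}$ is also $\delta$-generic, so Poincar\'e duality gives the statement for $H^i_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, the reduction of $\tau$ has no cohomology below degree $d$. The cohomology of $\tau$ is finitely generated, so the long exact sequence for multiplication by a uniformizer gives (a). In the compact case it also gives vanishing above degree $d$. Moreover $H^d$ is then exact on modules with generic factors. So an eigensystem as in (b) occurs in the reduction of the free module $H^d(\Sh_K(\mathbb C),\tau)$, and it lifts by the Deligne--Serre lemma.
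\end{proof}

\begin{Remarks}
a) The constant $\delta$ is effective but very large. Our genericity condition involves all cocharacters of bounded size, and not only the coroots. So Theorem \ref{main} does not contain the results of \cite{LS1}, \cite{LS2} at good primes, although it allows weights in every restricted alcove.

b) We exclude type $D^{\mathbb H}$ because the reduction to Hodge type and the local model diagram of \cite{KPZ} both require additional choices there. We have not checked that these choices can be made with $g$ bounded.
\end{Remarks}

\end{document}
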